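\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F_3}
\newcommand{\MZ}{\mathcal{MZ}}
\newcommand{\MZb}{\overline{\mathcal{MZ}}}
\newcommand{\mz}{\mathfrak{mz}}
\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ep}{\epsilon}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\BF}{\mathrm{BF}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{\sc Zeta generators: the sharp degree bound\\ and the depth of multizeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The zeta generator $\sigma_w$ in genus one is an infinite series of derivations of a free Lie algebra on two letters. Dorigoni et al.\ proved that it is determined by its parts of degree less than $2w$. We show that degree at most $w+1+2\lfloor (w-3)/6\rfloor\le 4w/3$ suffices, and that this bound is optimal for every odd $w\ge 11$.

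The underlying result in genus zero is the depth bound predicted by the Broadhurst--Kreimer conjecture. In particular, every multizeta value of weight $w$ is a rational linear combination of multizeta values of depth at most $(w+1)/3$. The proof reduces the Galois action on the fundamental group of the thrice-punctured sphere modulo $3$. We also prove the conjectured closed formula for $\sigma_w$ at modular depth two.
\end{abstract}

\section{Introduction}

Motivic multizeta values (MZVs) are governed by a free Lie algebra with one generator in each odd weight $w\ge3$. Dorigoni, Doroudiani, Drewitt, Hidding, Kleinschmidt, Schlotterer, Schneps and Verbeek \cite{D} singled out canonical generators $g_w(x,y)$ and studied the derivations $\sigma_w$ that they induce in genus one. Their Theorem 1.3.1 says that the infinite series $\sigma_w$ is fixed by its parts of degree $<2w$. In this work we find the exact threshold. This amounts to finding the depth that is needed to span the MZVs of a given weight.

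We use the notation of \cite{D}. Thus $\MZ$ is the algebra of motivic MZVs, $\MZb$ is its quotient by $\zeta_2^{\mathfrak m}$, and the motivic Lie algebra and the graded duals are spaces of non-commutative polynomials,
\[
\mz^\vee\subset\MZb^\vee\subset\MZ^\vee\subset\Q\langle x,y\rangle\,.
\]
A subscript $w$ denotes the part of weight (degree) $w$. The \emph{depth} of a non-zero polynomial is the smallest $y$-degree of its monomials. Throughout, we set
\begin{equation}
\mu(w):=\max\{d\in\ZZ:\ 3d\le w,\ d\equiv w \bmod 2\}\,.
\end{equation}
For odd $w$ this is $1+2\lfloor (w-3)/6\rfloor$.

\subsection{The sharp degree bound in genus one}

Let $\BF_n={\rm B}_n/n!$, where ${\rm B}_n$ are the Bernoulli numbers, and put
\[
t_{12}=[a,b]\,,\qquad A=a+\sum_{n\ge1}\BF_n\,\ad_b^n(a)\,.
\]
Every $h\in\mz^\vee$ defines a derivation $\tau_h$ of the completion of ${\rm Lie}[a,b]$ \cite{En,HM,Sch}. It depends linearly on $h$, its homogeneous parts have positive degree, and it satisfies
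\begin{equation}\label{tau}
\tau_h(t_{12})=0\,,\qquad \tau_h(A)=[A,h(t_{12},A)]\,,
\end{equation}
see \cite[section 5.3]{D}. Conjugating by the switch $\theta:a\leftrightarrow b$ gives $\sigma_h=\theta(\tau_h)$. For $h=g_w$ these derivations are written $\tau_w$ and $\sigma_w$.

\begin{thm}\label{thmA}
Let $w\ge3$ and $h,h'\in\mz^\vee_w$.
\begin{itemize}
\item[(i)] If $\sigma_h$ and $\sigma_{h'}$ agree in all degrees $\le w+\mu(w)$, then $h=h'$. In particular, the zeta generator $\sigma_w$ is determined by its parts of degree
\[
\le\ w+1+2\Big\lfloor\frac{w-3}{6}\Big\rfloor\ \le\ \frac{4w}{3}\,.
\]
\item[(ii)] The bound is optimal for every $w\ge10$. For each $h$ there is an $h'\neq h$ such that $\sigma_h$ and $\sigma_{h'}$ agree in all degrees $<w+\mu(w)$.
\end{itemize}
\end{thm}

For $w<10$ we have $\dim\mz_w^\vee\le1$, so the lowest part of $\sigma_h$ already determines it.

\medskip\noindent{\bf Examples.} Only even degrees occur in $\sigma_w$, so the bound of \cite{D} is effectively $2w-2$. The comparison is as follows.
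\[
\begin{array}{l|cccccccc}
w&11&13&15&17&19&21&23&25\\ \hline
\text{bound of \cite{D}}&20&24&28&32&36&40&44&48\\
\text{sharp bound}&14&16&20&22&24&28&30&32
\end{array}
\]

\subsection{The sharp depth bound in genus zero}

Let $W_w$ be the set of tuples $\mathbf w=(w_1,\dots,w_r)$ of odd integers $\ge3$ with sum $w$, and put $\mu(\mathbf w)=\sum_i\mu(w_i)$.

\begin{thm}\label{thmB}
Let $w\ge2$.
\begin{itemize}
\item[(i)] For every $d$, the MZVs of depth $\le d$ span a subspace of $\MZb_w$ of dimension at least $\#\{\mathbf w\in W_w:\mu(\mathbf w)\le d\}$.
\item[(ii)] The MZVs of depth $\le\mu(w)$ span $\MZb_w$. Equivalently, every non-zero element of $\MZb^\vee_w$ has depth $\le\mu(w)$.
\item[(iii)] For $w\ge10$, the space $\mz_w^\vee$ contains an element of depth exactly $\mu(w)$.
\item[(iv)] The smallest $d$ for which the MZVs of depth $\le d$ span $\MZ_w$ is $\lfloor (w+1)/3\rfloor$. In particular, every real MZV of weight $w$ is a $\Q$-linear combination of real MZVs of weight $w$ and depth $\le(w+1)/3$.
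\end{itemize}
\end{thm}

\begin{rmk}
The Broadhurst--Kreimer conjecture \cite{BK}, in its motivic form \cite{BrDepth}, gives the Hilbert series of $\MZb$ in weight $t$ and depth $s$ as
\[
\bigg(1-\frac{t^3s}{1-t^2}+\frac{t^{12}(s^2-s^4)}{(1-t^4)(1-t^6)}\bigg)^{-1}.
\]
It therefore predicts (ii), in agreement with the tables of \cite{BBV}. The best earlier bound for all weights that we know of is $w/2$. It follows from duality, and also from Brown's basis of MZVs with entries $2$ and $3$ \cite{BrMT}.
\end{rmk}

\subsection{The closed formula at modular depth two}

For even $k\ge0$, Tsunogai's derivation $\ep_k$ of degree $k$ satisfies $\ep_k(a)=\ad_a^k(b)$ and $\ep_k(t_{12})=0$, with $\ep_0(b)=0$. Put $\ep_k^{(j)}=\ad_{\ep_0}^j(\ep_k)$, read as zero for $j<0$. Let $\uu$ be the Lie algebra generated by the $\ep^{(j)}_k$ with $k\ge2$, let $\uu^3=[\uu,[\uu,\uu]]$, and set
\begin{equation}\label{sd}
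s^d(\ep_k,\ep_l)=\frac{(d-2)!}{(k-2)!\,(l-2)!}\sum_{i=0}^{d-2}(-1)^i\big[\ep_k^{(k-2-i)},\ep_l^{(l-d+i)}\big]\,.
\end{equation}
Finally, $z_w$ denotes the $\mathfrak{sl}_2$-invariant component of $\sigma_w$, which has degree $2w$.

\begin{thm}\label{thmC}
For every odd $w\ge3$, the following congruence holds modulo $\uu^3$ in each degree, with $d$ running over odd and $k$ over even integers:
\begin{align}
\sigma_w\equiv{}& z_w-\frac{\ep_{w+1}^{(w-1)}}{(w-1)!}
-\frac12\sum_{d=3}^{w-2}\frac{\BF_{d-1}}{\BF_{w-d+2}}\sum_{k=d+1}^{w-1}\BF_{k-d+1}\BF_{w-k+1}\,s^d(\ep_k,\ep_{w+d-k})\label{closed}\\
&-\sum_{d=5}^{w}\BF_{d-1}\,s^d(\ep_{d-1},\ep_{w+1})-\frac12\BF_{w+1}\,s^{w+2}(\ep_{w+1},\ep_{w+1})\notag\\
&+\sum_{k\ge w+3}\BF_k\sum_{j=0}^{w-2}\frac{(-1)^j\binom{k-2}{j}^{-1}}{j!\,(w-2-j)!}\big[\ep_{w+1}^{(w-2-j)},\ep_k^{(j)}\big]\,.\notag
\end{align}
\end{thm}

The double sum in the first line was conjectured in \cite[section 7.4.1]{D}, and all the other terms were proved in that work. The $d=3$ part is due to Brown \cite{BrZeta}, who also pointed out its link with the period polynomials of Eisenstein series.

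\subsection{Methods and outlook}

The generators $g_w$ have depth one, but their depth-one parts satisfy relations coming from cusp forms. This makes it hard to bound the depth of a combination of their brackets. We work instead with $3$-integral generators whose reductions modulo $3$ have depth $\mu(w)$. The lowest parts of these reductions turn out to satisfy no relations at all.

Several ingredients come from earlier work. The recursion on Galois elements in section \ref{secrec} is a variant of a construction of Sharifi \cite{Sh}, which extends work of Ihara \cite{Ih2}. Deligne \cite{De} proved freeness for depth-graded cyclotomic Lie algebras by reducing modulo a prime and passing to a quotient where the Ihara action simplifies, and section \ref{secfree} follows this strategy. Characteristic $2$ is used in the recent proof of the Deligne--Drinfeld conjecture by OpenAI \cite{OA}. In Willwacher's version \cite{W}, the generators arise by iterating an operator of weight two, as ours do. There, however, the generator of weight $5$ already has depth greater than one, so the choice of the prime $3$ matters for our purpose. Our proofs do not use \cite{OA,W}.

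By \cite{OA}, $\mz^\vee$ is the Grothendieck--Teichm\"uller Lie algebra $\mathfrak{grt}_1$ up to $y\mapsto-y$. Hence our bounds hold for all of $\mathfrak{grt}_1$, and $\sigma_w$ can be recovered from its truncation by solving the linear equations that define $\mathfrak{grt}_1$. The argument of \cite{D} for the bound $2w$ also applies to the possibly larger double shuffle Lie algebra, for which we do not prove Theorem \ref{thmA}. Nor do we obtain the exact dimensions predicted by Broadhurst and Kreimer.

\section{Background on multizetas and the Galois action}

In this section we state the known results on which the proofs rely.

\subsection{Motivic MZVs and Ihara operators}

Let $h$ be a polynomial in $x,y$ over any commutative ring. The Ihara derivation $D_h$ sends $x\mapsto0$ and $y\mapsto[y,h]$. We write
\[
\hat h(u)=hu+D_h(u)
\]
for the operator denoted $h\diamond u$ in \cite{D}. One has $[\hat g,\hat h]=\widehat{\{g,h\}}$, where $\{g,h\}=[g,h]+D_g(h)-D_h(g)$ is the Ihara bracket. The following facts are due to Deligne, Goncharov and Brown \cite{DG,BrMT}; see \cite[section 1.1]{D} for this formulation.
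\begin{itemize}
\item[(M1)] The space $\MZb^\vee$ contains $1$ and is stable under $\hat h$ for $h\in\mz^\vee$. Moreover, $\dim\MZb_w=\#W_w$.
\item[(M2)] The Lie algebra $\mz^\vee$ is free on the $g_w=\ad_x^{w-1}(y)+(\text{depth}\ge2)$ with odd $w\ge3$. There are also $g_w\in\MZ^\vee_w$ of depth one for even $w\ge 2$. The polynomials $\hat g_{w_1}\cdots\hat g_{w_r}(g_k)$, with $w_i\ge3$ odd and $k\ge2$, form a basis of $\MZ^\vee$ in positive weight.
\item[(M3)] The Lie algebra $\mathfrak g:=\{h(x,-y):h\in\mz^\vee\}$ lies in $\mathfrak{grt}_1$. In particular, $h(y,x)=(-1)^{w+1}h(x,y)$ for $h\in\mz_w^\vee$.
\end{itemize}
The substitution $y\mapsto-y$ preserves depth and is compatible with $h\mapsto\hat h$.

\subsection{The Galois action on the pro-3 fundamental group}

Let $F$ be the pro-$3$ fundamental group of $\mathbb P^1_{\overline\Q}\setminus\{0,1,\infty\}$ at the standard tangential base point at $0$. It is free on loops $X,Y$ around $0,1$. Let $\chi$ be the $3$-adic cyclotomic character. An element $\rho\in{\rm Gal}(\overline\Q/\Q)$ acts by
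\[
\rho(X)=X^{\chi(\rho)}\,,\qquad\rho(Y)=f_\rho^{-1}Y^{\chi(\rho)}f_\rho\,,
\]
where $f_\rho\in[F,F]$ and $f_{\rho\rho'}=f_\rho\,\rho(f_{\rho'})$ \cite{Ih1}. We identify $\ZZ_3[[F]]$ with $\ZZ_3\langle\langle x,y\rangle\rangle$ by
\begin{equation}\label{cayley}
X=\frac{2+x}{2-x}\,,\qquad Y=\frac{2+y}{2-y}\,.
\end{equation}
Then $T_\rho(u):=f_\rho\,\rho(u)$ defines a linear action of the Galois group on this ring. We need four standard facts.
\begin{itemize}
\item[(G1)] Complex conjugation $\iota$ has $\chi(\iota)=-1$ and $f_\iota=1$. By \eqref{cayley}, $T_\iota$ acts as $(-1)^n$ in degree $n$.
\item[(G2)] We have $f_\rho=1\pm\frac{1}{24}(\chi(\rho)^2-1)[x,y]+(\text{degree}\ge3)$.
\item[(G3)] If $\chi(\rho)=1$, the coefficient of $x^2y$ in $f_\rho$ is $\pm\kappa_3(\rho)/16$, where $\kappa_3$ is the third Soul\'e character. Modulo $3$, this is the Kummer character of $(1-\zeta)(1-\zeta^2)^4=3(1-\zeta^2)^3$, where $\zeta=e^{2\pi i/3}$.
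\item[(G4)] If $\chi(\rho)=1$ and $f_\rho=1+h+(\text{degree}>w)$ with $h$ homogeneous of degree $w$, then $h\in\mathfrak g_w\otimes\Q_3$.
\end{itemize}
For (G1)--(G3) see \cite{Ih1,Ih2}. Statement (G4) holds because the unipotent torsor of paths from $0$ to $1$ is a mixed Tate motive over $\ZZ$ \cite{DG}. The kernel of $\chi$ thus acts on its $3$-adic realization through the unipotent motivic Galois group, and the graded Lie algebra of that group acts through $\mathfrak g$.

\section{Zeta generators modulo 3}

In this section we construct the $3$-integral generators and compute their parts of lowest depth modulo $3$.

\subsection{A recursion for integral generators}\label{secrec}

We say that an operator on power series has \emph{order} $\ge n$ if it raises the degree by at least $n$. Its \emph{$n$-th component} is the part that raises the degree by exactly $n$.

Fix $\gamma$ with $\chi(\gamma)=4$. The $0$-th component of $T_\gamma$ acts as $4^n$ in degree $n$. From \eqref{cayley} we get
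\[
\gamma(x)=\frac{4x+x^3}{1+\frac32x^2+\frac1{16}x^4}\equiv x+x^3+(\text{degree}\ge5)\pmod 3\,,
\]
and $\gamma(y)$ is the same series in $y$ conjugated by $f_\gamma$. Put $C=[x,y]$. By (G2), $f_\gamma=1+\kappa C+\cdots$, where $\kappa=\pm5/8$ is a $3$-adic unit. Hence
\begin{equation}\label{Lambda}
T_\gamma\equiv1+\Lambda+(\text{order}\ge3)\pmod3\,,\qquad \Lambda:=P_x+\kappa\hat C+P_y\,.
\end{equation}
Here $P_x$ is the derivation $x\mapsto x^3$, $y\mapsto0$, and $P_y$ is the derivation $x\mapsto0$, $y\mapsto y^3$.

\begin{prop}\label{lift}
For odd $w\ge3$ there are elements $\psi_w\in\mathfrak g_w\otimes\Q_3$ with coefficients in $\ZZ_3$ such that
\[
\psi_3\equiv\pm\,\ad_x^2(y)+(\text{depth}\ge2)\,,\qquad\hat\psi_{w+2}\equiv[\Lambda,\hat\psi_w]\pmod 3\,.
\]
\end{prop}

\begin{proof}
For $w\ge3$, let $G^w$ be the normal subgroup of those $\rho$ for which $\chi(\rho)=1$ and $T_\rho-1$ has order $\ge w$. For such $\rho$ we have $f_\rho=T_\rho(1)=1+h+(\text{degree}>w)$ with $h$ of degree $w$. The $w$-th component of $T_\rho-1$ is then $\hat h$. The polynomial $h$ has coefficients in $\ZZ_3$ and lies in $\mathfrak g_w\otimes\Q_3$ by (G4). We construct elements $\rho_w\in G^w$ and take $\psi_w$ to be the corresponding $h$.

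The field $\Q(\mu_{3^\infty})$ is abelian over $\Q$, so it does not contain $\sqrt[3]3$. Choose $\rho_3$ fixing this field and moving $\sqrt[3]3$. Then $\rho_3\in G^3$ by (G2), and $\psi_3$ has the stated form by (G3).

Given $\rho_w$, put
\[
\rho'=\gamma\rho_w\gamma^{-1}\rho_w^{-4^w}\,,\qquad \rho_{w+2}=\iota\rho'\iota^{-1}\rho'^{-1}\,.
\]
Since $2w\ge w+3$, the map $\rho\mapsto T_\rho-1$ is additive on $G^w$ modulo order $w+3$. With $\delta=T_{\rho_w}-1$ we therefore have
\[
T_{\rho'}-1=T_\gamma\delta T_\gamma^{-1}-4^w\delta+(\text{order}\ge w+3)\,.
\]
The $w$-th component of this operator is zero. By \eqref{Lambda}, its $(w+2)$-th component is congruent to $[\Lambda,\hat\psi_w]$ modulo $3$. By (G1), passing from $\rho'$ to $\rho_{w+2}$ multiplies the $n$-th component by $(-1)^n-1$ for $n\le w+2$. This removes the component $n=w+1$ and multiplies the component $n=w+2$ by $-2\equiv1$. So $\rho_{w+2}\in G^{w+2}$ has the required property.
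\end{proof}

\subsection{The parts of lowest depth}

From here to the end of section \ref{secfree} we work over $\FF$. Set
\begin{equation}
h_3=\ad_x^2(y)\,,\quad h_5=\ad_x^4(y)\,,\quad h_7=\ad_x^6(y)\,,\quad h_6=[\ad_x^3(y),\ad_x(y)]\,.
\end{equation}

\begin{prop}\label{lowest}
Write $w=3+2j+6m$ with $j\in\{0,1,2\}$ and $m\ge0$, so that $\mu(w)=2m+1$. Then, modulo $3$,
\[
\hat\psi_w=\pm\,\ad_{\hat h_6}^{\,m}(\hat h_{3+2j})+(\text{terms raising the $y$-degree by more than }\mu(w))\,.
\]
\end{prop}

\begin{proof}
The three summands of $\Lambda$ raise the $y$-degree by $0$, $1$ and $2$. Evaluating on $x$ and $y$, and using $\ad_{x^3}=\ad_x^3$, we find
\[
P_x^3=0\,,\qquad[P_x,P_y]=0\,,\qquad[P_x,\hat h]=\widehat{P_xh}\,,\qquad P_x\,\ad_x^n(y)=n\,\ad_x^{n+2}(y)\,.
\]
For the first identity, recall that the cube of a derivation is a derivation in characteristic $3$. The last two identities prove the case $m=0$. Since $\ad_\Lambda^3=\ad_{\Lambda^3}$, it remains to show that $\Lambda^3=-\hat h_6$ up to terms raising the $y$-degree by at least $3$.

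Put $U=\kappa\hat C+P_y$ and $C'=P_xC=[x^3,y]$. In characteristic $3$,
\[
\Lambda^3=P_x^3+[P_x,[P_x,U]]+[U,[U,P_x]]+U^3\,.
\]
The first term vanishes, and so does the second because $P_xC'=0$. The last term raises the $y$-degree by at least $3$. The lowest part of the third term is $\kappa^2[\hat C,[\hat C,P_x]]=\widehat{\{C',C\}}$. Finally,
\[
D_{C'}(C)=[C,C']+[y,\ad_x^4(y)]\,,\qquad D_C(C')=[C',C]+[y,\ad_x^4(y)]\,,
\]
which gives $\{C',C\}=-[C',C]=-h_6$.
\end{proof}

\section{Four free operators in characteristic 3}\label{secfree}

In this section we show that the operators appearing in Proposition \ref{lowest} satisfy no relations.

\subsection{Reduction to an alphabet of four letters}

We say that a family of operators \emph{acts freely on $1$} if the values at $1$ of all words in these operators are linearly independent.

\begin{thm}\label{free}
The operators $\hat h_3,\hat h_5,\hat h_6,\hat h_7$ on $\FF\langle x,y\rangle$ act freely on $1$.
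\end{thm}

It suffices to prove this in a quotient of $\FF\langle x,y\rangle$ on which the operators act. Since $\hat h(ux)=\hat h(u)x$, we may first discard all words ending in $x$. What remains is the tensor algebra on the vector space $\FF[x]$, where $\varphi\in\FF[x]$ stands for $\varphi(x)y$. We identify $\FF[x]^{\otimes s}$ with $\FF[x_0,\dots,x_{s-1}]$.

Encode a polynomial $h$ of $y$-degree $r$ as $H(x_0,\dots,x_r)$ via $x^{n_0}y\cdots yx^{n_r}\mapsto x_0^{n_0}\cdots x_r^{n_r}$, and put $\bar H=H(x_0,\dots,x_{r-1},0)$. We have $\hat h(u)=uh+(D_h+\ad_h)(u)$. The derivation $D_h+\ad_h$ kills $y$ and sends $\varphi(x)$ to $[h,\varphi(x)]$. On the tensor algebra we therefore get
\begin{equation}\label{tensor}
\hat h=R_{\bar H}+\partial_H\,,\qquad\partial_H(\varphi)=H(x_0,\dots,x_r)\big(\varphi(x_r)-\varphi(x_0)\big)\,,
\end{equation}
where $R_v(u)=uv$ and $\partial_H$ is a derivation.

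By \eqref{tensor}, these operators descend to the tensor algebra on $\FF[x]/I$ for any ideal $I$. We take
\[
I=(\xi^4)\,,\qquad \xi=x-1\,.
\]
The resulting algebra is $\FF\langle p_0,p_1,p_2,p_3\rangle$, where the letter $p_j$ is the class of $\xi^j$. Thus the word $p_{j_0}\cdots p_{j_{s-1}}$ corresponds to $\xi_0^{j_0}\cdots\xi_{s-1}^{j_{s-1}}$, with $\xi_i=x_i-1$. Note that $p_0$ is a letter and not the unit.

The function $\omega(u,v)=u^3v-uv^3$ is biadditive and alternating. The encodings of our four polynomials are therefore
\begin{equation}\label{Hs}
H_n=(\xi_0-\xi_1)^{n-1}\quad(n=3,5,7)\,,\qquad H_6=\omega(\xi_0,\xi_1)+\omega(\xi_1,\xi_2)+\omega(\xi_2,\xi_0)\,.
\end{equation}
Expanding $\bar H_n=x^{n-1}$ for $n=3,5,7$ and $\bar H_6=\omega(x_0,x_1)$ gives
\begin{equation}\label{Hbars}
\bar H_3=p_0-p_1+p_2\,,\quad\bar H_5=p_0+p_1+p_3\,,\quad\bar H_7=p_0-p_3\,,\quad\bar H_6=[p_0+p_3,\,p_0+p_1]\,.
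\end{equation}
We abbreviate $\partial_{H_n}$ to $\partial_n$. All these derivations kill $p_0$.

\subsection{Leading components}

We replace the four operators by
\[
Q_0=\hat h_7\,,\qquad Q_1=\hat h_5-\hat h_7\,,\qquad Q_2=\hat h_3+\hat h_5+\hat h_7\,,\qquad Q_3=\hat h_6+[\hat h_7,\hat h_5]\,.
\]
This substitution is an automorphism of the free associative algebra on four generators. It is thus enough to show that the $Q_i$ act freely on $1$.

Give a word in the $p_j$ the bidegree (number of $p_3$, number of $p_0$), and order bidegrees lexicographically. Each $Q_i$ is a finite sum of bihomogeneous operators. Let $L_i$ be the summand of lowest bidegree.

\begin{lemma}\label{lead}
Put $q=[p_3,p_1]$. Then
\[
L_0=R_{p_0}\,,\qquad L_1=R_{p_1}\,,\qquad L_2=R_{p_2}+\partial'\,,\qquad L_3=-R_q+\partial''\,.
\]
Here $\partial'$ is the derivation that sends $p_3$ to $[p_2,p_3]$ and kills the other letters. The derivation $\partial''$ kills $p_0$ and sends $p_j$ to $[q,p_j]$ for $j=1,2,3$.
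\end{lemma}

\begin{proof}
Multiplication by a monomial in the $\xi_i$ never lowers the number of letters $p_3$ in a word. Multiplication by $\xi_i^3$ either kills the word or raises this number by one. By \eqref{Hs}, $H_5$ and $H_6$ lie in the ideal generated by the cubes $\xi_i^3$, and $H_7$ lies in the square of that ideal. So $\partial_5$ and $\partial_6$ raise the number of $p_3$ by at least one, and $\partial_7$ raises it by at least two. Directly from \eqref{tensor},
\[
\partial_3(p_1)=[p_0,p_3]\,,\qquad\partial_3(p_2)=[p_1,p_3]\,,\qquad\partial_3(p_3)=[p_2,p_3]\,.
\]
Together with $\bar H_7=p_0-p_3$, $\bar H_5-\bar H_7=p_1-p_3$ and $\bar H_3+\bar H_5+\bar H_7=p_2$, this gives $L_0$, $L_1$ and $L_2$.

Next, we have $Q_3=R_v+\partial_6+[\partial_7,\partial_5]$ with
\[
v=\bar H_6+[\bar H_5,\bar H_7]+\partial_7(\bar H_5)-\partial_5(\bar H_7)\,.
\]
By \eqref{Hbars}, the first two terms add up to $3[p_3,p_0]+2[p_3,p_1]=-q$. Every word in the last two terms contains $p_3$ at least twice, since $\partial_5(p_0)=0$. Hence $Q_3=-R_q+\partial_6$ up to terms that raise the number of $p_3$ by at least two.

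For $j\ge1$, expand $\partial_6(p_j)=H_6\cdot(\xi_2^j-\xi_0^j)$ into six products using \eqref{Hs}. Four of them miss one of the variables $\xi_0,\xi_1,\xi_2$, so all their words contain $p_0$. The other two are
\[
\omega(\xi_0,\xi_1)\,\xi_2^j-\xi_0^j\,\omega(\xi_1,\xi_2)=qp_j-p_jq\,.
\]
So the lowest component of $Q_3$ has bidegree $(1,0)$ and equals $-R_q+\partial''$.
\end{proof}

\subsection{Proof of Theorem \ref{free}}

Suppose that the words in the $Q_i$ satisfy a non-trivial linear relation at $1$. Give $Q_i$ the bidegree of $L_i$, and keep only the words of lowest total bidegree. This yields a non-trivial relation for the $L_i$. So it suffices to show that the $L_i$ act freely on $1$.

The two-sided ideal generated by $[p_2,p_3]$ contains the image of $\partial'$. It is stable under $\partial''$, because $\partial''[p_2,p_3]=[q,[p_2,p_3]]$. We pass to the quotient $B$ by this ideal, where $L_i=R_{p_i}$ for $i=0,1,2$.

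The elements $p_0,p_1,p_2,q$ generate a free subalgebra of $B$. To see this, note that the words avoiding $p_3p_2$ form a basis of $B$. Order words of equal length lexicographically, with $p_3>p_2>p_1>p_0$. Rewriting $p_3p_2$ as $p_2p_3$ lowers a word. The largest word in a product of $p_0,p_1,p_2,q$ is obtained by replacing each $q$ by $p_3p_1$. This is a basis word, and it determines the product.

Now fix $i_1,\dots,i_n\in\{0,1,2\}$. By the previous paragraph we may identify
\[
q^{m_0}p_{i_1}q^{m_1}\cdots p_{i_n}q^{m_n}\quad\text{with the commutative monomial}\quad q_0^{m_0}q_1^{m_1}\cdots q_n^{m_n}\,.
\]
Since $\partial''(q)=[q,q]=0$, the operator $L_3$ acts on these monomials as multiplication by
\[
\ell_n=-q_n+\sum_{1\le j\le n,\ i_j\neq0}(q_{j-1}-q_j)\,.
\]
Let $\ell_0,\dots,\ell_{n-1}$ be the corresponding forms for the initial segments of $(i_1,\dots,i_n)$. Then
\begin{equation}\label{words}
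L_3^{m_n}L_{i_n}\cdots L_3^{m_1}L_{i_1}L_3^{m_0}(1)=\ell_0^{m_0}\ell_1^{m_1}\cdots\ell_n^{m_n}\,.
\end{equation}
The form $\ell_j$ involves only $q_0,\dots,q_j$. Its coefficient of $q_j$ is $-1$ or $-2$, which is non-zero in $\FF$. So $\ell_0,\dots,\ell_n$ are algebraically independent, and the elements \eqref{words} are linearly independent as the exponents vary. Different sequences $(i_1,\dots,i_n)$ give different direct summands of the free algebra on $p_0,p_1,p_2,q$. Every word in the $L_i$ occurs exactly once in \eqref{words}, so the theorem follows. \qed

\section{The sharp bounds}

We now lift Theorem \ref{free} to characteristic zero and then pass to genus one.

\subsection{Proof of Theorem \ref{thmB}}

(i) Let $\pi_d$ be the truncation of polynomials to $y$-degree $\le d$. The coefficient of a word $u$ in an element of $\MZb^\vee_w$ is its pairing with $\zeta^{\mathfrak m}(u)$. Shuffle regularization expresses $\zeta^{\mathfrak m}(u)$ through convergent words of the same $y$-degree. The dimension in (i) is therefore the rank of $\pi_d$ on $\MZb_w^\vee$.

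For $\mathbf w\in W_w$, put
\[
\Psi_{\mathbf w}=\hat\psi_{w_1}\cdots\hat\psi_{w_r}(1)\in\ZZ_3\langle x,y\rangle\,.
\]
By (M1) and Proposition \ref{lift}, $\Psi_{\mathbf w}(x,-y)$ lies in $\MZb_w^\vee\otimes\Q_3$. Write $w_i=3+2j_i+6m_i$ as in Proposition \ref{lowest}. Modulo $3$, the polynomial $\Psi_{\mathbf w}$ has no terms of $y$-degree below $\mu(\mathbf w)$, and its part of $y$-degree $\mu(\mathbf w)$ is
\begin{equation}\label{leadPsi}
\pm\,\ad_{\hat h_6}^{\,m_1}(\hat h_{3+2j_1})\cdots\ad_{\hat h_6}^{\,m_r}(\hat h_{3+2j_r})(1)\,.
\end{equation}
Expand this into words in the four operators, and order the words lexicographically with $\hat h_6$ largest. The largest word is $\hat h_6^{m_1}\hat h_{3+2j_1}\cdots\hat h_6^{m_r}\hat h_{3+2j_r}$, and it determines $\mathbf w$. By Theorem \ref{free}, the polynomials \eqref{leadPsi} are linearly independent over $\FF$.

It follows that the $\pi_d\Psi_{\mathbf w}$ with $\mu(\mathbf w)\le d$ are linearly independent modulo $3$: in a relation, consider the smallest value of $\mu(\mathbf w)$ that occurs. They are then linearly independent over $\Q_3$. This proves (i).

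\medskip\noindent(ii) Every $\mathbf w\in W_w$ satisfies $3\mu(\mathbf w)\le w$ and $\mu(\mathbf w)\equiv w\bmod2$. Hence $\mu(\mathbf w)\le\mu(w)$. By (i) and (M1), the truncation $\pi_{\mu(w)}$ is injective on $\MZb_w^\vee$.

\medskip\noindent(iii) Let $e=\{g_3,g_9\}-3\{g_5,g_7\}$. Its part of $y$-degree two vanishes by the Ihara--Takao relation \cite{Ih2}. By the parity theorem, the depth of a non-zero homogeneous element of $\mz^\vee$ has the parity of its weight \cite{IKZ,BrDepth}. So $e$ has depth $\ge4$.

Put $d=\mu(w)$. Then $w-3d\in\{0,2,4\}$, and $d\ge4$ if $w=3d\ge10$. In these three cases take respectively
\[
\ad_{g_3}^{\,d-4}(e)\,,\qquad\ad_{g_3}^{\,d-1}(g_5)\,,\qquad\ad_{g_3}^{\,d-1}(g_7)\,,
\]
where $\ad$ refers to the Ihara bracket. This element has weight $w$ and is non-zero by (M2). Its depth is at least $d$, because the Ihara bracket adds $y$-degrees. By (ii) its depth is exactly $d$.

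\medskip\noindent(iv) By (ii) and induction on the weight, $\MZ_w$ is spanned by products of $(\zeta_2^{\mathfrak m})^j$ with MZVs of weight $w-2j$ and depth $\le(w-2j)/3$. For $j\ge1$, the power $(\zeta_2^{\mathfrak m})^j$ is a rational multiple of $\zeta^{\mathfrak m}_{2j}$. The stuffle relation then expresses the product through MZVs of depth at most $1+(w-2j)/3\le(w+1)/3$. The period map gives the same statement for real MZVs.

For optimality, write $w=3j+k$ with $k\in\{2,3,4\}$. By (M2), $\hat g_3^{\,j}(g_k)$ is a non-zero element of $\MZ_w^\vee$ of depth at least $j+1=\lfloor(w+1)/3\rfloor$. It annihilates all MZVs of smaller depth, so these do not span $\MZ_w$. \qed

\subsection{Proof of Theorem \ref{thmA}}

The link with genus one is the following observation from \cite[section 5.3]{D}, whose proof we include.

\begin{lemma}\label{degree}
If $h\in\mz_w^\vee$ is non-zero of depth $d$, then the lowest non-zero part of $\sigma_h$ has degree $w+d$.
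\end{lemma}

\begin{proof}
The switch preserves degrees, so we may consider $\tau_h$. By (M3), $d$ is also the smallest $x$-degree in $h$. Let $h^{(d)}$ be the part of $h$ of that $x$-degree. The lowest part of $[A,h(t_{12},A)]$ is $[a,h^{(d)}(t_{12},a)]$, of degree $w+d+1$. It is non-zero because $a$ and $t_{12}$ generate a free Lie algebra.

Let $\delta$ be the lowest non-zero part of $\tau_h$. If $\delta(a)$ were zero, then $\delta(t_{12})=0$ would give $[a,\delta(b)]=0$. As $\delta(b)$ has degree at least two, this would force $\delta=0$. So $\delta(a)$ is the lowest part of $\tau_h(A)$, and \eqref{tau} shows that $\delta$ has degree $w+d$.
\end{proof}

Part (i) of Theorem \ref{thmA} follows by applying the lemma and Theorem \ref{thmB} (ii) to $h-h'$. For part (ii), take $h'-h$ to be the element provided by Theorem \ref{thmB} (iii). \qed

\section{Zeta generators at modular depth two}

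In this section we prove Theorem \ref{thmC}. The argument is independent of the previous sections.

\subsection{Reduction to finitely many coefficients}

By \cite[Proposition 7.3.4]{D}, the congruence \eqref{closed} holds up to highest-weight vectors of modular depth two in degrees $<2w$. These are the linear combinations of the $s^d(\ep_k,\ep_{w+d-k})$ in its first line. Only their coefficients remain to be found.

Fix an odd $d$ with $3\le d\le w-2$, and write $t^d=\theta(s^d)$. By the result just quoted, the part of $\tau_w$ of degree $w+d$ satisfies
\begin{equation}\label{ansatz}
(\tau_w)_{w+d}\equiv-\BF_{d-1}\,t^d(\ep_{d-1},\ep_{w+1})+\sum_{k=d+1}^{w-1}c_k\,t^d(\ep_k,\ep_{w+d-k})\pmod{\uu^3}
\end{equation}
for some rational $c_k$, with $k$ even. For $d=3$ the first term is zero, since $\ep_2$ is central. As $s^d$ is symmetric for odd $d$, we may assume $c_k=c_{w+d-k}$. We must show that the $c_k$ can be replaced by
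\begin{equation}\label{c0}
c_k^0=-\frac{\BF_{d-1}}{2\,\BF_{w-d+2}}\,\BF_{k-d+1}\BF_{w-k+1}\,.
\end{equation}
We will use Pollack's relations \cite{Po}, which Hain and Matsumoto \cite{HM} lifted to relations in $\uu$:
\begin{itemize}
\item[(P)] If $\sum_{k=d+1}^{w-1}r_kX^{k-d}Y^{w-k}$ is the odd period polynomial of a cusp form of weight $w-d+2$ for ${\rm SL}_2(\ZZ)$, with rational $r_k$, then $\sum_kr_k\,t^d(\ep_k,\ep_{w+d-k})\in\uu^3$.
\end{itemize}

\subsection{Symbols of derivations}

As in \cite{Po}, we filter by the lower central series of the derived algebra. Let $\nn^1$ be the derived algebra of ${\rm Lie}[a,b]$, and let $\nn^{r+1}=[\nn^1,\nn^r]$. Infinite series are treated degree by degree.

We identify $\nn^1/\nn^2$ with polynomials in $v=(\alpha,\beta)$ via $f\mapsto f(\ad_a,\ad_b)t_{12}$. Since $\nn^1$ is free, $\nn^2/\nn^3$ is then the space of antisymmetric polynomials in $v_1,v_2$, where $v_i=(\alpha_i,\beta_i)$. Writing $f_i=f(v_i)$, the bracket of $f$ and $g$ is $f_1g_2-g_1f_2$. On $\nn^2/\nn^3$, the operators $\ad_a$ and $\ad_b$ act as $\alpha:=\alpha_1+\alpha_2$ and $\beta:=\beta_1+\beta_2$. Put $v_0=-v_1-v_2$. Let $\Sym$ and $\Alt$ denote the sums over the six permutations of $v_0,v_1,v_2$, without and with signs.

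Let $\dd^r$ be the space of derivations that kill $t_{12}$ and map $a,b$ into $\nn^r$. Since $\nn^1$ is the ideal generated by $t_{12}$, they map $\nn^s$ into $\nn^{s+r}$. In particular $\uu^3\subset\dd^3$. For $\delta\in\dd^r$ with $r=1,2$, the condition $\delta(t_{12})=0$ reads $\beta\,\delta(a)=\alpha\,\delta(b)$ in $\nn^r/\nn^{r+1}$. Hence $\delta(a)=\alpha f$ and $\delta(b)=\beta f$ there, for a unique polynomial $f$. We call $f$ the \emph{symbol} of $\delta$.

\begin{lemma}\label{symb}
Let $\delta,\delta'\in\dd^1$ have symbols $f,g$.
\begin{itemize}
\item[(i)] If $G\in\nn^1$ has class $\varphi$, then $\delta(G)$ has class $\varphi_1f_2-f_1\varphi_2+\varphi(v_1+v_2)(f_1-f_2)$ in $\nn^2/\nn^3$.
\item[(ii)] If $f$ and $g$ are even, then $[\delta,\delta']\in\dd^2$ has symbol $-\Alt(f_1g_2)$.
\item[(iii)] For $k\ge 2$, the symbol of $\ep_k^{(j)}$ is $(\beta\partial_\alpha)^j\alpha^{k-2}$.
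\end{itemize}
\end{lemma}

\begin{proof}
Lift $f,g$ to $\tilde f,\tilde g\in\nn^1$. The derivation $\delta+\ad_{\tilde f}$ maps $a,b$ into $\nn^2$ and sends $t_{12}$ to $[\tilde f,t_{12}]$. So it sends $G$ to $\varphi(v_1+v_2)(f_1-f_2)$ modulo $\nn^3$, which gives (i).

By the Jacobi identity, $[\delta,\delta'](a)\equiv\big[a,[\tilde f,\tilde g]+\delta\tilde g-\delta'\tilde f\,\big]$ modulo $\nn^3$. By (i), the symbol is $g_1f_2-f_1g_2+g_0(f_1-f_2)-f_0(g_1-g_2)$, which is (ii).

For (iii), the case $j=0$ is the definition of $\ep_k$. The rest follows because $\ep_0$ acts as $\beta\partial_\alpha$ on $\nn^1/\nn^2$ and $[\ep_0,\delta](a)\equiv[a,\ep_0\tilde f]$ modulo $\nn^2$.
\end{proof}

\begin{prop}\label{symbtau}
The derivation $(\tau_w)_{w+d}$ lies in $\dd^2$ and has symbol $\BF_{d-1}\Alt(\Pi)$, where $\Pi=\alpha_1^{-1}\beta_1^{d-2}\alpha_2^{w-1}$.
\end{prop}

\begin{proof}
We have $A=a-\varphi(\ad_b)t_{12}$ with $\varphi(\beta)=\sum_{n\ge1}\BF_n\beta^{n-1}$. By (M2) and (M3), the part of $g_w$ that is linear in $x$ is $\ad_y^{w-1}(x)$. So \eqref{tau} gives $\tau_w(A)\equiv\ad_A^w(t_{12})+E$ modulo $\nn^3$. Here $E\in\nn^2$ comes from the part of $g_w$ that is quadratic in $x$, and it has degree $w+3$. Expanding $\ad_A^w$ to first order in $\varphi$, and using Lemma \ref{symb} (i), we find modulo $\nn^3$
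\begin{align*}
\tau_w(A)&\equiv\ad_a^w(t_{12})-\varphi_1\frac{\alpha^w-\alpha_2^w}{\alpha_1}+\varphi_2\frac{\alpha^w-\alpha_1^w}{\alpha_2}+E\,,\\
\ep_{w+1}(A)&\equiv\ad_a^w(t_{12})-\varphi_1\alpha_2^{w-1}+\varphi_2\alpha_1^{w-1}-\varphi(\beta)\big(\alpha_1^{w-1}-\alpha_2^{w-1}\big)\,.
\end{align*}
The derivation $\delta=\tau_w-\ep_{w+1}\in\dd^1$ thus satisfies $\delta(a)\equiv\delta(A)\equiv0$ modulo $\nn^2$. Hence $\delta\in\dd^2$, and so $\delta(a)\equiv\delta(A)$ modulo $\nn^3$. Its symbol is therefore
\[
\frac{\varphi_1}{\alpha_1}\big(\alpha_2^{w-1}-\alpha^{w-1}\big)+\frac{\varphi_2}{\alpha_2}\big(\alpha^{w-1}-\alpha_1^{w-1}\big)+\frac{\varphi(\beta)}{\alpha}\big(\alpha_1^{w-1}-\alpha_2^{w-1}\big)+\frac E\alpha\,.
\]
The part of $\delta$ of degree $w+d$ comes from the term $\BF_{d-1}\beta^{d-2}$ of $\varphi$. Since $(\alpha,\beta)=-v_0$ and $d,w$ are odd, this term contributes $\BF_{d-1}\Alt(\Pi)$.
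\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

By \cite[Lemma 5.1.5]{D}, $\theta(\ep_k^{(k-2-i)})=-\frac{(k-2-i)!}{i!}\ep_k^{(i)}$. This derivation has symbol $-\frac{(k-2)!}{i!}\alpha^{k-2-i}\beta^i$. Put $\Delta=\alpha_1\beta_2-\alpha_2\beta_1$, which is alternating in $v_0,v_1,v_2$. By \eqref{sd}, Lemma \ref{symb} (ii) and the binomial theorem, the symbol of $t^d(\ep_k,\ep_l)$ for $k,l\ge d$ is
\[
-\Alt\big(\Delta^{d-2}\alpha_1^{k-d}\alpha_2^{l-d}\big)=-\Delta^{d-2}\Sym\big(\alpha_1^{k-d}\alpha_2^{l-d}\big)\,.
\]
For $(k,l)=(d-1,w+1)$, the term $i=d-2$ of the binomial expansion is absent from \eqref{sd}. That term equals $-\Pi$. The symbol of $t^d(\ep_{d-1},\ep_{w+1})$ is therefore
\[
-\Delta^{d-2}\Sym\big(\alpha_1^{-1}\alpha_2^{w-d+1}\big)-\Alt(\Pi)\,.
\]
Now take symbols in \eqref{ansatz} and compare with Proposition \ref{symbtau}. The terms $\Alt(\Pi)$ cancel, and we obtain
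\begin{equation}\label{ceq}
\Sym\Big(\sum_{k=d+1}^{w-1}c_k\,\alpha_1^{k-d}\alpha_2^{w-k}\Big)=\BF_{d-1}\Sym\big(\alpha_1^{-1}\alpha_2^{w-d+1}\big)\,.
\end{equation}

The numbers \eqref{c0} also solve \eqref{ceq}. Indeed, $\frac12\coth(z/2)=\sum_{n\ge0}\BF_{2n}z^{2n-1}$, and the addition theorem says that $\Sym\big(\coth(\alpha_1/2)\coth(\alpha_2/2)\big)$ is constant. Its part of degree $w-d>0$ gives
\[
\Sym\Big(\sum_{k=d+1}^{w-1}\BF_{k-d+1}\BF_{w-k+1}\,\alpha_1^{k-d}\alpha_2^{w-k}\Big)+2\,\BF_{w-d+2}\Sym\big(\alpha_1^{-1}\alpha_2^{w-d+1}\big)=0\,.
\]
Consequently, the polynomial $r(\alpha_1,\alpha_2)=\sum_k(c_k-c_k^0)\,\alpha_1^{k-d}\alpha_2^{w-k}$ is symmetric, is odd in each variable, and satisfies
\[
r(\alpha_1,\alpha_2)+r(\alpha_2,\alpha_0)+r(\alpha_0,\alpha_1)=0\,.
\]
These are the period relations. By the Eichler--Shimura theorem, $r$ is the odd period polynomial of a cusp form of weight $w-d+2$. By (P), we may therefore replace $c_k$ by $c^0_k$ in \eqref{ansatz}. Applying the switch gives \eqref{closed}. \qed

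\end{document}
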